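# Social Optimum of a Stochastic Collective Choice Model under Collision Avoidance

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines the large-population limit of the social optimum in a collective choice model where congestion is caused by collisions. The $N$ agents are balls of diameter $\varepsilon$ in $\mathbb R^n$, with linear inertial dynamics, quadratic costs and actuator noise of intensity $\theta$. Each collision costs $\beta$, and $\beta=\infty$ forbids collisions. When $N\varepsilon^{n-1}$ converges to a positive constant, we prove that the optimal cost converges to the value of a mean field control problem. The horizon and the constant are arbitrary. The congestion term of the limit is Boltzmann's collision frequency, so it depends on relative velocities as well as on density. It is charged at the price $\theta(1-e^{-\beta/\theta})$, which stays finite when collisions are forbidden. We also show that the best decentralized strategies pay the full price $\beta$. Their loss of optimality therefore does not vanish as the population grows.

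## I. Introduction

Crowds and fleets of vehicles are large populations whose members pursue individual destinations in a shared space. Planning for them is usually tractable only through a continuum model. The reliability of such a model depends on its congestion term, which is meant to measure what agents lose by having to avoid one another.

One approach represents congestion by a regular function of the agents' empirical distribution. Toumi, Malhamé and Le Ny [1], building on [2], do so in a linear quadratic collective choice model by rewarding the quadratic spread of the population. They prove that a decentralized continuum strategy is asymptotically optimal, and they propose stochastic dynamics as a further problem. For regular interactions, asymptotic optimality of decentralized strategies is a general fact [3], [4], and sharp rates are known [5]. Another approach starts from a continuum model with a cost or constraint on the density [6], [7], a penalty on velocity differences [8], or a collision intensity [9]. In both approaches the congestion term is a modeling choice, and its relation to agents of finite size is delicate [10].

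The closest derivations from microscopic exclusion come from statistical physics. For Brownian particles without inertia, and for dilute Bose gases, a short-range interaction produces a term quadratic in the density [11]–[13]. Correlations lower its coefficient from the integral of the potential to a multiple of the scattering length [12], [13]. For Newtonian hard spheres, large deviations from the Boltzmann equation have been obtained over short times [14].

This article keeps the destinations and the quadratic tracking and control costs of [1], adds noise, and replaces the quadratic congestion term by collisions between inertial agents. We work in the Boltzmann–Grad scaling $N\varepsilon^{n-1}\to\mu$. Our main result, Theorem 2, states that the optimal social cost converges to

$$
\min\Big\{\text{mean individual cost}+\mu\,\theta\big(1-e^{-\beta/\theta}\big)\frac{\omega}{2}\int_0^T\!\!\iiint|v-w|\,f(t,q,v)f(t,q,w)\,dq\,dv\,dw\,dt\Big\}.
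$$

The minimum is over the controls of one representative agent, $f$ is the density of its position and velocity, and $\omega$ is the volume of the unit ball of $\mathbb R^{n-1}$. We know of no earlier derivation of a velocity-dependent congestion cost from optimal collision avoidance.

The price has a simple explanation. Control effort equals $\theta$ times relative entropy, and suppressing a Poisson number of collisions with mean $m$ takes entropy $m$. The difficulty is that each agent meets an order-one number of others, so the usual Poisson inequalities do not give the correct exponent. We split the noise into a finite-dimensional part and a part with short memory, in the spirit of finite-range decompositions of Gaussian fields [15]. Given the first part, each collision depends on few others, and those inequalities become sharp.

Section II states the model, and Section III treats a finite population. Section IV studies the limiting problem. Section V proves convergence and evaluates decentralized strategies, and Section VI concludes. Table I lists the main notation. Constants $C$ may change from line to line, and subscripts show what they depend on besides the model data.

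**Table I. Notation**

| Symbol | Meaning |
|---|---|
| $n$, $N$, $D$ | Space dimension, population size, number of destinations |
| $[y]_R^2$ | The quadratic form $y^TRy$ |
| $\mathcal X$, $\lVert x\rVert$ | Space of state paths on $[0,T]$, and its supremum norm |
| $H(\cdot\mid\cdot)$ | Relative entropy |
| $P_a$ | Law of an uncontrolled agent starting at rest at $a$ |
| $P$, $\mathbb P$ | The laws $\int P_a\,\mathcal P_0(da)$ and $\bigotimes_iP_{q_i^0}$ |
| $\eta^N$ | Empirical measure of the $N$ state paths |
| $p$ | The number $1-e^{-\beta/\theta}\in(0,1]$ |

## II. Problem Formulation

We consider $N$ balls of diameter $\varepsilon=\varepsilon_N$ in $\mathbb R^n$, $n\ge2$. Agent $i$ has position $q_i$, velocity $v_i=\dot q_i$ and state $x_i=\mathrm{col}(q_i,\dot q_i,\dots,q_i^{(k-1)})$, where $k\ge2$. We identify a position path with its state path. The dynamics are

$$
dx_i=(Ax_i+Bu_i)\,dt+\sqrt\theta\,BR_u^{-1/2}\,dW_i. \tag{1}
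$$

Here $A$ is a block companion matrix with arbitrary last block row, and $B=\mathrm{col}(0,\dots,0,B_1)$ with $B_1$ invertible. The matrix $R_u$ is positive definite, $\theta>0$, and the $W_i$ are independent standard Brownian motions. The case $k=2$ describes agents controlled by a force. As in the stochastic choice model of [16], the noise covariance is proportional to $BR_u^{-1}B^T$.

Given destinations $d_1,\dots,d_D$ in the state space and positive semidefinite matrices $R_d,M$, a path costs

$$
c(x)=\min_{1\le j\le D}\Big\{\frac12\int_0^T[x(t)-d_j]^2_{R_d}\,dt+\frac12[x(T)-d_j]^2_M\Big\}.
$$

Thus an agent may revise its choice until time $T$. We use only that $c\ge0$ and

$$
|c(x+y)-c(x)|\le C\|y\|(1+\|x\|+\|y\|). \tag{2}
$$

Agents $i$ and $j$ *collide* during a set of times if $|q_i-q_j|<\varepsilon$ at one of these times. Let $X^N$ be the number of pairs that collide during $[0,T]$. For $\beta\in(0,\infty]$, the social cost is

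$$
J^N_{soc}=\frac1N\,\mathbb E\Big[\sum_{i=1}^N\Big(c(x_i)+\frac12\int_0^T[u_i]^2_{R_u}dt\Big)+\beta X^N\Big].
$$

We set $\infty\cdot0=0$, so that $\beta=\infty$ requires almost surely collision-free motion.

A *strategy* consists of a filtered probability space carrying the Brownian motions $W_i$ and progressively measurable controls $u_i$. It is *decentralized* if the pairs $(W_i,u_i)$ are independent, as when each agent observes only its own motion. All strategies may depend on all initial positions. We write $J^N_{opt}$ and $J^N_{dec}$ for the infima of $J^N_{soc}$ over all strategies and over decentralized ones.

The following assumptions hold throughout.

**Assumption 1.** The agents start at rest, $x_i(0)=\mathrm{col}(q_i^0,0,\dots,0)$, at deterministic points of a compact set $E$. For some $c_0>0$, we have $|q_i^0-q_j^0|\ge c_0N^{-1/n}$ whenever $i\ne j$. The empirical measure of the $q_i^0$ converges weakly to a law $\mathcal P_0$.

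**Assumption 2.** $N\varepsilon^{n-1}\to\mu\in(0,\infty)$.

The spacing condition implies that $\mathcal P_0$ has a bounded density. Remark 2 shows that Assumption 2 is the critical scaling.

## III. The Problem for a Population of Finite Size

In this section, we express the optimal cost as an expectation over uncontrolled agents. We then split their noise and estimate the probability that two of them collide.

### A. A Formula for the Optimal Cost

The next lemma is a standard consequence of Föllmer's entropy formula; see Appendix A. We use the convention $0^0=1$.

**Lemma 1.** The quantity $NJ^N_{opt}$ is the infimum of

$$
\theta H(\mathbb Q\mid\mathbb P)+\int\Big(\sum_ic(x_i)+\beta X^N\Big)d\mathbb Q \tag{3}
$$

over laws $\mathbb Q$ on $\mathcal X^N$, and $NJ^N_{dec}$ is its infimum over product laws. Moreover,

$$
J^N_{opt}=-\frac\theta N\log Z^N,\qquad Z^N=\mathbb E_{\mathbb P}\Big[e^{-\sum_ic(x_i)/\theta}(1-p)^{X^N}\Big]. \tag{4}
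$$

If $Z^N>0$, an optimal strategy exists. Its path law has density proportional to the integrand in (4).

### B. Splitting the Noise

Let $\delta=T/L$ for an integer $L\ge2$, and let $\mathcal T_l=[(l-1)\delta,l\delta]$. The following lemma is proved in Appendix B.

**Lemma 2.** A path with law $P_a$ can be written as a sum $\bar x+Y$ of independent Gaussian paths. The *coarse path* $\bar x$ lies in a finite-dimensional space $\mathcal V$ of paths that start at rest and have positions in $W^{k,2}$. Its law $\Pi_a$ depends on $a$ only through translation by $e^{At}\mathrm{col}(a,0,\dots,0)$. The path $Y$ is centered, $Y(0)=0$, and its law does not depend on $a$. In addition:

(a) $Y$ is a function of finitely many independent random elements. Its restrictions to $\mathcal T_l$ and $\mathcal T_{l'}$ use disjoint sets of these elements when $|l-l'|\ge2$.

(b) $\sigma_\delta:=(\mathbb E\|Y\|^2)^{1/2}\to0$ as $\delta\to0$. For independent copies $Y_i$, the event $\mathcal B^N=\{\frac1N\sum_i\|Y_i\|^2>\sigma_\delta\}$ has probability at most $e^{-Nb_\delta}$, where $b_\delta\to\infty$ as $\delta\to0$.

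(c) The Cameron–Martin space of $Y$ contains every $W^{k,2}$ position path that vanishes near $t=0$.

(d) If $\bar x\in\mathcal V$ starts at $a$ and $\|\bar x\|\le K$, then the law of $\bar x+Y$ on $[0,\delta/2]$ is at most $C_{K,\delta}$ times the corresponding marginal of $P_a$.

Put $\Pi=\int\Pi_a\,\mathcal P_0(da)$. For a finite measure $\nu$ on $\mathcal V$, let $\mathcal S\nu$ be its convolution with the law of $Y$. Then $\mathcal S\Pi=P$, and $H(\mathcal S\nu\mid P)\le H(\nu\mid\Pi)$ when $\nu$ is a probability measure.

By (c), $Y(t)$ is nondegenerate for $t>0$. Hence the position and velocity of $\bar x+Y$ at time $t$ have a Gaussian density, denoted $f_{\bar x}(t,q,v)$.

### C. Collisions Between Two Agents

The next two lemmas are proved in Appendices C and D.

**Lemma 3.** Fix $\delta$ and a finite union $\mathcal T$ of closed intervals in $(0,T]$. Let $Y'$ be an independent copy of $Y$. As $\varepsilon\to0$,

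$$
\varepsilon^{1-n}\Pr(\bar x+Y\text{ and }\bar x'+Y'\text{ collide during }\mathcal T)\to\Gamma_{\mathcal T}(\bar x,\bar x')
$$

uniformly on bounded subsets of $\mathcal V^2$, where $\Gamma_{\mathcal T}$ is the continuous function

$$
\Gamma_{\mathcal T}(\bar x,\bar x')=\omega\int_{\mathcal T}\iiint|v-w|\,f_{\bar x}(t,q,v)f_{\bar x'}(t,q,w)\,dq\,dv\,dw\,dt.
$$

For a finite measure $\eta\ll P$, let $f_\eta(t,q,v)$ be the density of $(q(t),v(t))$ under $\eta$.

**Lemma 4.** (i) $\rho_*:=\sup_{0<t\le T}\sup_q\int(1+|v|)f_P(t,q,v)\,dv$ is finite.

(ii) For all small $s$, all large $N$ and every $i$,

$$
\sum_{j\ne i}\mathbb P(i\text{ and }j\text{ collide during }[0,s])\le Cs.
$$

## IV. The Limiting Problem

### A. Defining the Limiting Cost

For a law $\eta$ on $\mathcal X$, let $I(\eta)=H(\eta\mid P)$ if its initial position has law $\mathcal P_0$, and let $I(\eta)=\infty$ otherwise. The sublevel sets of $I$ are weakly compact. As in Lemma 1, $\theta I(\eta)$ is the least control cost with which one agent can realize $\eta$.

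For a finite measure $\eta\ll P$, define

$$
\mathcal C(\eta)=\frac\omega2\int_0^T\iiint|v-w|\,f_\eta(t,q,v)f_\eta(t,q,w)\,dq\,dv\,dw\,dt.
$$

For $\kappa>0$, set

$$
J_\kappa(\eta)=\theta I(\eta)+\int c\,d\eta+\kappa\,\mathcal C(\eta),\qquad J_{opt}(\kappa)=\inf_\eta J_\kappa(\eta).
$$

Sums containing $I(\eta)$ are infinite when $I(\eta)=\infty$. Since $|v-w|\le(1+|v|)(1+|w|)$, Lemma 4(i) gives $\mathcal C(P)<\infty$.

### B. Existence and Structure of Minimizers

The functional $\mathcal C$ is not convex, so its lower semicontinuity rests on strong compactness. The next two lemmas are proved in Appendices E and F.

**Lemma 5.** If $\eta_m\to\eta$ weakly and $\sup_mI(\eta_m)<\infty$, then $f_{\eta_m}\to f_\eta$ in $L^1((0,T)\times\mathbb R^{2n})$. In particular, $I+\kappa\mathcal C$ has compact sublevel sets.

Call $\eta=gP$ *regular* if $g$ is nonnegative, bounded and continuous, has bounded support, and satisfies $\int g\,dP_a=1$ for all $a\in E$.

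**Lemma 6.** (i) $J_{opt}(\kappa)$ is the infimum of $J_\kappa$ over regular laws.

(ii) Let $\eta=gP$ be regular. Let $\nu_{\delta,a}$ be the normalization of $g\Pi_a$, and put $\nu_\delta=\int\nu_{\delta,a}\,\mathcal P_0(da)$. There is $K$ such that, for small $\delta$, the $\nu_{\delta,a}$ are supported in $\{\|\bar x\|\le K\}$ and $\nu_\delta\le K\Pi$. As $\delta\to0$,

$$
H(\nu_\delta\mid\Pi)\to I(\eta),\qquad\int c\,d\nu_\delta\to\int c\,d\eta,\qquad\mathcal C(\mathcal S\nu_\delta)\to\mathcal C(\eta).
$$

The following theorem, proved in Appendix G, identifies the minimizers as equilibria of a kinetic mean field game.

**Theorem 1.** For each $\kappa>0$, the infimum $J_{opt}(\kappa)$ is attained. The function $J_{opt}$ is finite, continuous and strictly increasing, and it tends to infinity with $\kappa$. Every minimizer $\eta$ also minimizes the single-agent cost $\eta'\mapsto\theta I(\eta')+\int(c+\kappa\Lambda_\eta)\,d\eta'$, where

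$$
\Lambda_\eta(x)=\omega\int_0^T\!\!\int|v(t)-w|\,f_\eta(t,q(t),w)\,dw\,dt.
$$

**Remark 1.** No functional of the spatial density can reproduce $\mathcal C$. Take planar double integrators with $B_1$ and $R_u$ equal to the identity, and let $\mathcal P_0$ be uniform on a centered disk. Put $\phi=\operatorname{sign}\det(q(T),v(T))$ and $\eta_\pm=(1\pm\phi)P$. These populations circulate in opposite directions.

Since $\phi$ is invariant under rotations and odd under reflections, $\eta_\pm$ have the same spatial density as $P$ at all times. By symmetry, $\mathcal C(\eta_\pm)=\mathcal C(P)+\mathcal C(\phi P)$, where $\mathcal C$ is extended as a quadratic form. The last term is negative, because the kernel $|v-w|$ is strictly negative definite on functions with zero integral. As $I(\eta_\pm)=\log2$, the cost $J_\kappa$ is not convex for large $\kappa$. This contrasts with the convexity result of [1].

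## V. Convergence of the Social Optimum

### A. A Conditional Poisson Formula

Apply Lemma 2 independently to each uncontrolled agent, so that $x_i=\bar x_i+Y_i$. The next lemma, proved in Appendix H, is the central estimate. It also applies along subsequences of $N$.

**Lemma 7.** For each $K\ge1$ there are $\delta_K>0$ and $C_K$ such that the following holds for $\delta\le\delta_K$. For each $N$, fix the coarse paths and a set $\mathcal A^N$ of agents with $\|\bar x_i\|\le K$. Suppose that the measure assigning mass $1/N$ to each $\bar x_i$, $i\in\mathcal A^N$, converges weakly to a measure $\nu\le K\Pi$.

(i) We have

$$
\limsup_N\frac1N\log\mathbb E\big[(1-p)^{X^N}\,\big|\,\bar x_1,\dots,\bar x_N\big]\le-p\mu\,\mathcal C(\mathcal S\nu)+C_K\delta.
$$

(ii) If $\mathcal A^N$ contains all agents, the lower limit is at least $-p\mu\,\mathcal C(\mathcal S\nu)-C_K\delta$.

### B. The Limit of the Optimal Cost

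Averaging over the coarse paths gives two bounds, proved in Appendices I and J.

**Lemma 8.** Let $F$ be a weakly lower semicontinuous function from the laws on $\mathcal X$ to $[0,\infty]$. Then

$$
\limsup_N\frac1N\log\mathbb E_{\mathbb P}\big[e^{-NF(\eta^N)}(1-p)^{X^N}\big]\le-\min\{F+I+p\mu\,\mathcal C\}.
$$

This remains true if the spacing condition is replaced by boundedness of the density of $\mathcal P_0$, and if a prescribed set of $o(N^2)$ pairs is omitted from $X^N$.

**Lemma 9.** For every regular $\eta$, $\ \liminf_N\frac\theta N\log Z^N\ge-J_{\mu\theta p}(\eta)$.

We can now state the main result.

**Theorem 2.** Let Assumptions 1 and 2 hold, and let $T>0$ and $\beta\in(0,\infty]$ be arbitrary. Put $\kappa^*=\mu\theta(1-e^{-\beta/\theta})$. Then

$$
\lim_{N\to\infty}J^N_{opt}=J_{opt}(\kappa^*).
$$

Moreover, let $U$ be a weakly open set containing all minimizers of $J_{\kappa^*}$. There is $\alpha>0$ such that, under an optimal strategy, $\Pr(\eta^N\notin U)\le e^{-\alpha N}$ for large $N$.

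*Proof.* Take $F(\eta)=\theta^{-1}\int c\,d\eta$ in Lemma 8. By (4), $\liminf_NJ^N_{opt}\ge J_{opt}(\kappa^*)$. Lemmas 9 and 6(i) give the matching upper limit.

Next redefine $F$ to be $+\infty$ on $U$, which preserves lower semicontinuity. Lemmas 1 and 8 give

$$
\limsup_N\frac\theta N\log\Pr(\eta^N\notin U)\le J_{opt}(\kappa^*)-\inf_{\eta\notin U}J_{\kappa^*}(\eta).
$$

The right side is negative because $J_{\kappa^*}$ has compact sublevel sets. ∎

**Remark 2.** The optimal cost is nondecreasing in $\varepsilon$. Theorems 1 and 2 therefore give $J^N_{opt}\to\infty$ when $N\varepsilon^{n-1}\to\infty$. When $N\varepsilon^{n-1}\to0$, the limit is the value $J_0$ without interaction. Indeed, the optimal law without interaction has a bounded density with respect to $P$, so $J_{opt}(\kappa)\le J_0+C\kappa$.

### C. Suboptimality of Decentralized Strategies

The next theorem, proved in Appendix K, shows that the asymptotic optimality of decentralized strategies found in [1] fails in the collision model.

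**Theorem 3.** If $\beta<\infty$, then $J^N_{dec}\to J_{opt}(\mu\beta)$. Consequently,

$$
\lim_{N\to\infty}\big(J^N_{dec}-J^N_{opt}\big)=J_{opt}(\mu\beta)-J_{opt}\big(\mu\theta(1-e^{-\beta/\theta})\big)>0.
$$

If $\beta=\infty$, then $J^N_{dec}\to\infty$, whereas $J^N_{opt}\to J_{opt}(\mu\theta)<\infty$.

## VI. Conclusion

This paper derives the congestion term of a stochastic collective choice model from collisions between its agents. The term is the Boltzmann collision frequency. A coordinated population pays at most $\theta$ for each collision that this frequency predicts, whereas a decentralized one pays the whole penalty.

The proof gives no convergence rate, and it uses the proportionality of the noise covariance to $BR_u^{-1}B^T$. It would be of interest to remove this condition, and to determine whether observing nearby agents suffices to attain the centralized limit.

## Appendix

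### A. Proof of Lemma 1

By (1), the path $x_i$ and the process $W_i+\theta^{-1/2}\int_0^\cdot R_u^{1/2}u_i\,dt$ determine each other. We use Föllmer's formula in the following form [17]. The law of a Brownian motion with adapted drift $b$ has entropy at most $\frac12\mathbb E\int|b|^2dt$ relative to Wiener measure. Every law of finite entropy is obtained, with equality, from a drift that is a nonanticipative function of the path.

Applying this to the whole population, or to each agent separately, gives the two assertions about (3). The rest is the Gibbs variational principle. ∎

### B. Proof of Lemma 2

Let $G^0,G^1$ be independent copies of the uncontrolled state process started at zero. Then

$$
x(t)=e^{At}\mathrm{col}(a,0,\dots,0)+\frac{G^0(t)+G^1(t)}{\sqrt2}
$$

has law $P_a$. For $r\in\{0,1\}$, let $z^r$ collect the states $G^r(l\delta)$ with $1\le l\le L$ and $l\equiv r\pmod 2$. Set

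$$
Y^r=G^r-\mathbb E[G^r\mid z^r],\qquad Y=\frac{Y^0+Y^1}{\sqrt2},\qquad\bar x=x-Y.
$$

By Gaussian conditioning, $Y$ is independent of $(z^0,z^1)$, and $\bar x$ is a linear function of $(a,z^0,z^1)$. Let $\mathcal V$ be the range of this linear map.

The Cameron–Martin space of $G^r$ consists of the $W^{k,2}$ position paths with zero initial state. It contains $\mathbb E[G^r\mid z^r]$, which gives the stated regularity of $\mathcal V$.

(a) By the Markov property, the restrictions of $Y^r$ to the intervals cut out by its conditioning times are independent. Each of these intervals consists of at most two consecutive intervals $\mathcal T_l$.

(b) Let $\hat G^r(t)$ be the last value of $G^r$ recorded in $z^r$ by time $t$, or zero if there is none. It is a function of $z^r$, so Jensen's inequality gives $\mathbb E\|Y^r\|^2\le4\mathbb E\|G^r-\hat G^r\|^2$. This tends to zero by path continuity and dominated convergence.

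Fernique's theorem [18] gives $\mathbb E\exp(\|Y\|^2/(C_0\sigma_\delta^2))\le2$ with a universal constant $C_0$. Markov's inequality then gives the claim with $b_\delta=1/(C_0\sigma_\delta)-\log2$.

(c) The Cameron–Martin space of $Y^r$ consists of the elements of that of $G^r$ whose state vanishes at the conditioning times. The space of $Y$ is the sum of these two spaces. Take a smooth function $\chi$ equal to $0$ near the even grid times and to $1$ near the odd ones. The decomposition $h=\chi h+(1-\chi)h$ proves (c).

(d) Using a linear right inverse, represent $\bar x$ by $(a,z^0,z^1)$ in a bounded set. Let $t_r\in\{\delta,2\delta\}$ be the first conditioning time of $G^r$, let $y_r$ be the value prescribed there, and let $\pi_t$ be the transition density. On $[0,\delta/2]$, the conditioned law of $G^r$ has density

$$
\pi_{t_r-\delta/2}\big(G^r(\delta/2),y_r\big)\big/\pi_{t_r}(0,y_r)
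$$

with respect to its unconditioned law. Since $(A,B)$ is controllable, these are nondegenerate Gaussian densities. The ratio is therefore bounded for bounded $y_r$. ∎

### C. Proof of Lemma 3

Choose $s>0$ with $\mathcal T\subset[s,T]$. The relative position of the two agents is $r=m+G$. Here $m$ is the difference of the coarse positions, and $G$ is distributed as $\sqrt2$ times the position of $Y$.

We use a standard Gaussian fact [18]. If $h_1,\dots,h_n$ are linearly independent Cameron–Martin paths, then $G=\sum_j\zeta_jh_j+G'$, where $\zeta$ is a nondegenerate Gaussian vector independent of $G'$.

*Step 1: self-intersections are negligible.* Fix $s\le t<t'\le T$. Apply the fact with $h_j=\chi e_j$, where $\chi$ is smooth, vanishes on $[0,t]$, and equals $1$ on $[t',T]$. Given $G'$, the event $r(t)\in r([t',T])$ requires $\zeta$ to lie on a $C^1$ curve. Since $n\ge2$, this has probability zero.

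Take rational $t'$ and use Fubini's theorem. Almost surely, almost every $t\in[s,T]$ is the last visit to $r(t)$. Thus $r$ is injective on a set of times of full measure.

*Step 2: pointwise convergence.* Now take $\chi=0$ near $0$ and $\chi=1$ on $[s,T]$. On this interval $r=\zeta+\tilde r$, where $\zeta$ has a centered Gaussian density $\varphi$ and is independent of $\tilde r$. Put $\Sigma=\tilde r(\mathcal T)$, and let $\Sigma^\varepsilon$ be its $\varepsilon$-neighborhood. The collision probability is $\mathbb E\int_{\Sigma^\varepsilon}\varphi$.

Every compact subset $\Sigma_0$ of a Lipschitz curve satisfies $\varepsilon^{1-n}\operatorname{vol}(\Sigma_0^\varepsilon)\to\omega\mathcal H^1(\Sigma_0)$ [19, Theorem 3.2.39]. Apply this to $\Sigma$ and to its compact subsets. It follows that $\varepsilon^{1-n}$ times Lebesgue measure on $\Sigma^\varepsilon$ converges weakly to $\omega\mathcal H^1|_\Sigma$.

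Covering the curve by balls gives $\varepsilon^{1-n}\operatorname{vol}(\Sigma^\varepsilon)\le C(1+\sup|\dot r|)$ for $\varepsilon\le1$. Dominated convergence, Step 1 and the area formula now give the limit

$$
\omega\,\mathbb E\int_{\mathcal T}\varphi(\tilde r(t))\,|\dot r(t)|\,dt.
$$

The function $y\mapsto\mathbb E[\varphi(y-\tilde r(t))|\dot r(t)|]$ is the continuous density of the measure $\mathbb E[|\dot r(t)|;\,r(t)\in dy]$. Its value at zero is therefore $\iiint|v-w|f_{\bar x}(t,q,v)f_{\bar x'}(t,q,w)\,dq\,dv\,dw$. This identifies the limit as $\Gamma_{\mathcal T}$.

*Step 3: uniformity.* Replacing $m$ by the Cameron–Martin path $\chi m$ does not change the collision event. By the Cameron–Martin formula, the normalized probability is

$$
e^{-|\chi m|_{CM}^2/2}\ \varepsilon^{1-n}\,\mathbb E\big[e^{\langle\chi m,G\rangle_{CM}};\ \min_{\mathcal T}|G|<\varepsilon\big].
$$

Apart from the first factor, this is a convex function of $m$, which ranges over a finite-dimensional space. Pointwise convergence of such functions to a finite limit is locally uniform, and the limit is continuous. ∎

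### D. Proof of Lemma 4

Under $P_a$, write $q(t)=\Phi(t)a+G(t)$, where $\Phi(0)$ is the identity and $G$ is centered Gaussian. The first block of $e^{At}B$ is $t^{k-1}B_1/(k-1)!+O(t^k)$. Hence there is $t_*>0$ such that, for $t\le t_*$, we have $|\Phi(t)a|\ge|a|/2$, and the eigenvalues of the covariance of $G(t)$ are comparable to $\ell_t^2$, where $\ell_t=t^{k-1/2}$.

(i) Let $t\le t_*$ and let $S$ be a Borel set. Conditioning on $G$ and using the bounded density of $\mathcal P_0$ gives

$$
\int(1+|v(t)|)\mathbf 1_{\{q(t)\in S\}}\,dP\le\mathbb E\Big[(C+|\dot G(t)|)\,\mathcal P_0\big(\Phi(t)^{-1}(S-G(t))\big)\Big]\le C\operatorname{vol}(S).
$$

For $t\ge t_*$, the density $f_P$ is a mixture of uniformly nondegenerate Gaussian densities with bounded means.

(ii) A path that enters the ball of radius $\varepsilon$ from outside the ball of radius $2\varepsilon$ must cross the shell between them. Thus every $C^1$ path $r$ on $[t_1,t_2]$ satisfies

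$$
\mathbf 1_{\{\min|r|<\varepsilon\}}\le\mathbf 1_{\{|r(t_1)|\le2\varepsilon\}}+\frac1\varepsilon\int_{t_1}^{t_2}|\dot r|\,\mathbf 1_{\{|r|\le2\varepsilon\}}\,dt. \tag{5}
$$

Take $r=q_i-q_j$ and $a_{ij}=q_i^0-q_j^0$. For large $N$ we have $|a_{ij}|\ge8\varepsilon$, so the first term vanishes when $t_1=0$. Gaussian regression gives

$$
\mathbb E\big[|\dot r(t)|\,\big|\,r(t)=y\big]\le C\big(1+|y-\Phi(t)a_{ij}|/\ell_t\big).
$$

For $|y|\le2\varepsilon$ we have $|y-\Phi(t)a_{ij}|\ge|a_{ij}|/4$. Multiplying by the density of $r(t)$ and integrating, we bound the probability of a collision during $[0,s]$, for $s\le t_*$, by

$$
C\varepsilon^{n-1}\int_0^s\ell_t^{-n}e^{-|a_{ij}|^2/(C\ell_t^2)}\,dt.
$$

By the spacing condition, at most $CN\rho^n$ indices $j\ne i$ satisfy $|a_{ij}|\le\rho$, for every $\rho>0$. The sum of the exponentials over $j$ is therefore at most $CN\ell_t^n$. Assumption 2 completes the proof. ∎

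### E. Proof of Lemma 5

Let $b$ bound $I(\eta_m)$, and hence also $I(\eta)$. Let $\xi$ be any of these laws, and let $\xi_t$ be its state marginal at time $t$. Denote by $h(t)$ the entropy of $\xi$ relative to $P$ on paths restricted to $[0,t]$. This function is nondecreasing and bounded by $b$.

Let $\pi_s$ be the uncontrolled transition kernel. The chain rule and Pinsker's inequality give

$$
\|\xi_t-\xi_{t-s}\pi_s\|_{L^1}\le\sqrt{2\big(h(t)-h(t-s)\big)}.
$$

The integral of the right side over $[s,T]$ is at most $\sqrt{2Tbs}$.

The kernel $\pi_s$ has a bounded continuous density. For fixed $t$ and $s$, the densities of $(\eta_m)_{t-s}\pi_s$ therefore converge pointwise, and hence in $L^1$ by Scheffé's lemma. It follows that

$$
\limsup_m\int_0^T\|(\eta_m)_t-\eta_t\|_{L^1}\,dt\le2s+2\sqrt{2Tbs}.
$$

Let $s\to0$ and take the marginals in $(q,v)$. The last assertion follows from Fatou's lemma. ∎

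### F. Proof of Lemma 6

(i) Let $\eta=gP$ have finite cost. Finite entropy implies $\int\|x\|^2d\eta<\infty$. By Lemma 4(i), the cross term in $\mathcal C(\eta+P)$ is at most $\omega\rho_*T\int(1+\|x\|)\,d\eta$. Thus

$$
\mathcal C(\eta+P)<\infty. \tag{6}
$$

For bounded $h\ge0$, put $m_h(a)=\int h\,dP_a$ and

$$
\mathcal Nh=\frac h{\max(m_h,1)}+(1-m_h)^+,
$$

where $m_h$ is evaluated at the initial position. Then $\int\mathcal Nh\,dP_a=1$ for all $a$, and $\mathcal N$ preserves continuity. We approximate in three stages.

1. Replace $g$ by $\mathcal N(\min(g,j))$. These functions are bounded, are dominated by $g+1$, and converge to $g$ almost everywhere as $j\to\infty$.
2. For bounded $g$, choose continuous $0\le h_j\le\sup g$ converging to $g$ almost everywhere, and use $\mathcal Nh_j$.
3. For bounded continuous normalized $g$, multiply by continuous cutoffs of bounded support that increase to $1$, and divide by the $P_a$-integral. These integrals tend to $1$ uniformly on $E$.

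At each stage, the three terms of $J_\kappa$ converge by dominated convergence. For $\mathcal C$, the marginal densities converge in $L^1$ and are dominated by $f_{\eta+P}$ or by a multiple of $f_P$, so (6) applies.

(ii) By Lemma 2(b), $\Pi_{a_\delta}\to P_a$ weakly whenever $a_\delta\to a$ and $\delta\to0$. Hence $\int g\,d\Pi_a\to1$ uniformly on $E$, which gives $K$.

The functions $g\log g$ and $cg$ are bounded and continuous, which gives the first two limits. Finally, $\mathcal S\nu_\delta\le KP$ and $\mathcal S\nu_\delta\to\eta$ weakly. The third limit follows from Lemma 5 and dominated convergence. ∎

### G. Proof of Theorem 1

Lemma 5 gives existence, and $J_\kappa(P)<\infty$. The function $J_{opt}$ is concave and finite on $(0,\infty)$, hence continuous.

Every law of finite entropy has a density in $(q,v)$, so it satisfies $\mathcal C>0$. Evaluating a smaller $\kappa$ at a minimizer proves strict monotonicity. If $J_{opt}$ were bounded, minimizers for $\kappa\to\infty$ would have a limit point with finite entropy and $\mathcal C=0$, by Lemma 5. This is impossible.

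Let $\eta$ be a minimizer. Then $\int\Lambda_\eta\,d\eta=2\mathcal C(\eta)$, and $\Lambda_\eta\in L^1(P)$ by (6). Take $\eta'$ with $I(\eta')<\infty$ and bounded density. Compare $\eta$ with $(1-s)\eta+s\eta'$, use the convexity of $I$, and let $s\downarrow0$. This gives

$$
\theta I(\eta')+\int(c+\kappa\Lambda_\eta)\,d\eta'\ge\theta I(\eta)+\int(c+\kappa\Lambda_\eta)\,d\eta.
$$

The first approximation in Appendix F extends the inequality to every $\eta'$ for which the left side is finite. ∎

### H. Proof of Lemma 7

We first state two inequalities. Consider finitely many events $\mathcal E_\alpha$, each determined by some members of an independent family. Let $\sim$ be a symmetric relation between distinct indices that holds whenever two events use a common member. Put

$$
m=\sum_\alpha\Pr(\mathcal E_\alpha),\qquad\Delta=\sum_{\{\alpha,\alpha'\}:\,\alpha\sim\alpha'}\Pr(\mathcal E_\alpha\cap\mathcal E_{\alpha'}),\qquad d=\max_\alpha\Big(\Pr(\mathcal E_\alpha)+\sum_{\alpha'\sim\alpha}\Pr(\mathcal E_{\alpha'})\Big).
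$$

If $d\le1/8$, then

$$
e^{-(1+7d)m}\le\Pr(\text{no }\mathcal E_\alpha\text{ occurs})\le e^{-m+2\Delta}. \tag{7}
$$

The upper bound follows from Suen's inequality [20, Theorem 2], which gives $\exp(-m+\Delta e^{2d})$. The lower bound follows from the Lovász local lemma [21, Lemma 5.1.1]. That lemma gives the bound $\prod_\alpha(1-y_\alpha)$ whenever $y_\alpha\in[0,1)$ and $\Pr(\mathcal E_\alpha)\le y_\alpha\prod_{\alpha'\sim\alpha}(1-y_{\alpha'})$. We take $y_\alpha=(1+4d)\Pr(\mathcal E_\alpha)$.

*Step 1: the events.* All probabilities below are conditional on the coarse paths. Fix a small $s<\delta/2$, put $\mathcal T_0=[0,s]$, and redefine $\mathcal T_1=[s,\delta]$. Mark each pair independently with probability $p$. The expectation in the lemma is then the probability that no marked pair collides.

For a pair $\{i,j\}\subset\mathcal A^N$, let $\mathcal E_{ijl}$ be the event that it is marked and collides during $\mathcal T_l$. Declare two events adjacent if they concern the same pair, or if they share one agent and $|l-l'|\le2$. By Lemma 2(a), this relation is admissible in (7).

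*Step 2: the mean.* For $l\ge1$, Lemma 3 gives, uniformly in the pair,

$$
N\Pr(\mathcal E_{ijl})=p\mu\,\Gamma_{\mathcal T_l}(\bar x_i,\bar x_j)+o(1).
$$

Therefore

$$
\frac1N\sum_{i<j}\sum_{l\ge1}\Pr(\mathcal E_{ijl})\to\frac{p\mu}2\iint\Gamma_{[s,T]}\,d\nu\,d\nu. \tag{8}
$$

The right side increases to $p\mu\,\mathcal C(\mathcal S\nu)$ as $s\downarrow0$.

Since $\Gamma_{\mathcal T}$ is additive in $\mathcal T$, Lemma 3 and inclusion–exclusion also give, uniformly in the pair,

$$
\Pr(\mathcal E_{ijl}\cap\mathcal E_{ijl'})=o(1/N)\qquad(l\ne l',\ \ l,l'\ge1). \tag{9}
$$

*Step 3: dependence.* The functions $\bar x\mapsto\int(1+|w|)f_{\bar x}(t,q,w)\,dw$ are bounded and equicontinuous on $\{\|\bar x\|\le K\}$, uniformly in $t\in[s,T]$ and $q$. Since $\mathcal S\nu\le KP$, weak convergence and Lemma 4(i) give, for large $N$,

$$
\sup_{t\ge s}\,\sup_q\ \frac1N\sum_{j\in\mathcal A^N}\int(1+|w|)f_{\bar x_j}(t,q,w)\,dw\le2K\rho_*.
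$$

Let $x$ be any deterministic path and let $l\ge1$. By (5),

$$
\sum_{j\in\mathcal A^N}\Pr(x_j\text{ collides with }x\text{ during }\mathcal T_l)\le CK\big(N\varepsilon^n+N\varepsilon^{n-1}\delta(1+\|x\|)\big).
$$

Since $N\varepsilon^n\to0$, this is at most $C_K\delta(1+\|x\|)$ for large $N$. The constant depends on neither $\delta$ nor $s$.

Now condition on $x_i$. The other agents remain independent, and $\mathbb E(1+\|x_i\|)^2\le C_K$. Hence, for $l,l'\ge1$,

$$
\sum_j\Pr(\mathcal E_{ijl})\le C_K\delta,\qquad\sum_{j\ne j'}\Pr(\mathcal E_{ijl}\cap\mathcal E_{ij'l'})\le C_K\delta^2. \tag{10}
$$

*Step 4: proof of (i).* Keep only the events with $l\ge1$, which can only increase the probability that none occurs. There are at most $5T/\delta$ choices of $(l,l')$ with $|l-l'|\le2$. By (9) and (10),

$$
d\le C_K\delta+o(1),\qquad\Delta\le N\big(C_K\delta+o(1)\big).
$$

For $\delta\le\delta_K$ small enough, apply (7) and (8), and then let $s\downarrow0$.

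This argument uses the spacing condition only through Lemma 4(i). Omitting $o(N^2)$ pairs does not change the limit (8), and it cannot increase $d$ or $\Delta$.

*Step 5: proof of (ii).* Include the events with $l=0$. Lemmas 2(d) and 4(ii) give $\sum_j\Pr(\mathcal E_{ij0})\le C_{K,\delta}\,s$ for every $i$. Choose $s$ so that this is at most $\delta$. Then, for large $N$,

$$
d\le C_K\delta,\qquad m/N\le p\mu\,\mathcal C(\mathcal S\nu)+\delta+o(1).
$$

Since $\mathcal C(\mathcal S\nu)\le K^2\mathcal C(P)$, the lower bound in (7) proves (ii). ∎

### I. Proof of Lemma 8

The function $F$ is an increasing limit of nonnegative bounded Lipschitz functions for the bounded Lipschitz metric. The corresponding minima converge, by Lemma 5. We may therefore assume that $F$ is bounded and Lipschitz.

Let $\nu^N$ be the empirical measure of the coarse paths. Outside $\mathcal B^N$, we have $|F(\eta^N)-F(\nu^N)|\le C\sqrt{\sigma_\delta}$.

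The coarse paths are independent, and their laws $\Pi_{q_i^0}$ depend continuously on their initial points. By the form of Sanov's theorem in [22, Theorem 3.5], $\nu^N$ satisfies a large deviation principle with good rate function $I_\delta$. Here $I_\delta(\nu)=H(\nu\mid\Pi)$ if the initial position has law $\mathcal P_0$, and $I_\delta(\nu)=\infty$ otherwise.

*Step 1: fixed $K$ and $\delta\le\delta_{K+1}$.* For $I_\delta(\nu)<\infty$, set

$$
\nu^{[K]}=\min\Big(\frac{d\nu}{d\Pi},K\Big)\mathbf 1_{\{\|\bar x\|\le K\}}\,\Pi.
$$

Consider deterministic coarse configurations whose empirical measures converge to $\nu$. They have subfamilies in $\{\|\bar x\|\le K+1\}$ whose measures converge to $\nu^{[K]}$. To select them, partition $\mathcal V$ into small $\nu$-continuity sets $S$, keep up to $\lfloor N\nu^{[K]}(S)\rfloor$ agents in each, and refine the partition slowly.

Lemma 7(i) thus bounds the upper limit of the conditional exponent by $-p\mu\,\mathcal C(\mathcal S\nu^{[K]})+C_{K+1}\delta$. This holds along every sequence converging to $\nu$. It therefore holds, up to any prescribed error, uniformly on some neighborhood of $\nu$ for large $N$. Shrink the neighborhood so that $F$ and $I_\delta$ on its closure are at least their values at $\nu$, up to the same error.

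Define

$$
a_\delta=\inf_\nu\big\{F(\nu)+I_\delta(\nu)+p\mu\,\mathcal C(\mathcal S\nu^{[K]})\big\}.
$$

Cover the compact set $\{I_\delta\le a_\delta\}$ by finitely many of these neighborhoods. Apply the large deviation upper bound to their closures and to the complement of their union. Together with Lemma 2(b), this bounds the upper limit in the lemma by

$$
\max\big\{-b_\delta,\ -a_\delta+C_{K+1}\delta+C\sqrt{\sigma_\delta}\big\}. \tag{11}
$$

*Step 2: removing the truncation.* Let $\delta\to0$, and let $K=K_\delta\to\infty$ so slowly that $\delta\le\delta_{K+1}$ and $C_{K+1}\delta\to0$. Choose $\lambda_\delta$ attaining $a_\delta$ within $\delta$. Testing with $\Pi$ shows that $a_\delta\le\sup F+p\mu\,\mathcal C(P)$. Hence $I_\delta(\lambda_\delta)$ is bounded.

Pass to a subsequence realizing $\liminf a_\delta$. Since $I(\mathcal S\lambda_\delta)\le I_\delta(\lambda_\delta)$, we may assume that $\mathcal S\lambda_\delta\to\eta$ weakly. Then $\lambda_\delta\to\eta$ as well, and $I(\eta)\le\liminf I_\delta(\lambda_\delta)$.

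The set on which $d\lambda_\delta/d\Pi>K$ or $\|\bar x\|>K$ has $\Pi$-measure at most $C/K$. The entropy inequality

$$
Q(S)\log\frac1{R(S)}\le H(Q\mid R)+\log2 \tag{12}
$$

shows that the mass of $\lambda_\delta-\lambda_\delta^{[K]}$ tends to zero. By Lemma 5, the marginal densities of $\mathcal S\lambda_\delta^{[K]}$ converge to $f_\eta$ in $L^1$. Fatou's lemma gives

$$
\liminf a_\delta\ge F(\eta)+I(\eta)+p\mu\,\mathcal C(\eta).
$$

Inserting this in (11) completes the proof. The two stated extensions follow from the end of Step 4 in Appendix H. ∎

### J. Proof of Lemma 9

Take $K$ and $\nu_\delta$ from Lemma 6(ii), and fix a small $\delta$. For a neighborhood $U$ of $\nu_\delta$, let $\mathcal G^N$ be the event that all coarse paths have norm at most $K$ and that their empirical measure $\nu^N$ lies in $U$.

By Lemma 7(ii), we can choose $U$ so that, on $\mathcal G^N$ and for large $N$,

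$$
\mathbb E\big[(1-p)^{X^N}\,\big|\,\bar x_1,\dots,\bar x_N\big]\ge e^{-N(p\mu\mathcal C(\mathcal S\nu_\delta)+2C_K\delta)},\qquad\int c\,d\nu^N\le\int c\,d\nu_\delta+\delta.
$$

Under $\bigotimes_i\nu_{\delta,q_i^0}$, the event $\mathcal G^N$ has probability tending to one by the law of large numbers. The entropy of this product relative to $\bigotimes_i\Pi_{q_i^0}$ is $NH(\nu_\delta\mid\Pi)+o(N)$, because $a\mapsto H(\nu_{\delta,a}\mid\Pi_a)$ is continuous. By (12), uncontrolled agents satisfy

$$
\Pr(\mathcal G^N)\ge e^{-NH(\nu_\delta\mid\Pi)-o(N)}.
$$

On $\mathcal G^N\setminus\mathcal B^N$, inequality (2) gives

$$
\frac1N\sum_ic(x_i)\le\bar c_\delta:=\int c\,d\nu_\delta+\delta+C_K\sqrt{\sigma_\delta}.
$$

Restricting (4) to this event, we obtain

$$
Z^N\ge e^{-N\bar c_\delta/\theta}\Big(e^{-N(H(\nu_\delta\mid\Pi)+p\mu\mathcal C(\mathcal S\nu_\delta)+2C_K\delta+o(1))}-e^{-Nb_\delta}\Big).
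$$

For small $\delta$ the second term is negligible, since $b_\delta\to\infty$. Let $N\to\infty$, then let $\delta\to0$, and use Lemma 6(ii). ∎

### K. Proof of Theorem 3

Suppose first that $\beta<\infty$.

*Upper bound.* Take a regular $\eta$, and give agent $i$ the law $\mathcal S\nu_{\delta,q_i^0}$ from Lemma 6(ii). The entropy per agent is at most $H(\nu_\delta\mid\Pi)+o(1)$. By (2), the mean path cost is at most $\int c\,d\nu_\delta+C_K\sigma_\delta+o(1)$.

To count collisions, condition on the coarse paths. Use Lemma 3 on $[s,T]$, and Lemmas 2(d) and 4(ii) on $[0,s]$. This gives

$$
\limsup_N\frac{\mathbb EX^N}N\le\mu\,\mathcal C(\mathcal S\nu_\delta)+C_{K,\delta}\,s.
$$

Let $s\to0$ and then $\delta\to0$. Lemmas 1 and 6 yield $\limsup_NJ^N_{dec}\le J_{opt}(\mu\beta)$.

*Lower bound.* Fix an integer $m\ge1$. Given any product law, replace each agent by $m$ independent copies. Count only collisions between copies of different agents, and charge $\beta/m$ for each. The individual terms in (3) are multiplied by $m$, and the expected number of collisions is multiplied by $m^2$. The cost per agent is therefore unchanged.

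The enlarged population has $mN$ agents and satisfies $mN\varepsilon^{n-1}\to m\mu$. Its limiting initial law is still $\mathcal P_0$, and only $O(N)$ pairs are omitted. The Gibbs variational principle and the extended form of Lemma 8 give

$$
\liminf_NJ^N_{dec}\ge J_{opt}\Big(m\mu\theta\big(1-e^{-\beta/(m\theta)}\big)\Big).
$$

As $m\to\infty$, the right side tends to $J_{opt}(\mu\beta)$ by Theorem 1. The gap is positive because $\theta(1-e^{-\beta/\theta})<\beta$ and $J_{opt}$ is strictly increasing.

Finally, $J^N_{dec}$ is nondecreasing in $\beta$. For $\beta=\infty$, its lower limit is therefore at least $J_{opt}(\kappa)$ for every $\kappa$, and so it is infinite by Theorem 1. ∎
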